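\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\lineclear}{\rule{0pt}{0pt}\nopagebreak\par\nopagebreak\noindent}
\newcommand{\heading}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cbar}{\overline{\C}}
\newcommand{\Circle}{{\mathbb S}^1}
\newcommand{\Sphere}{{\mathbb S}^2}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\Hc}{\mathcal H}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\theta}{\vartheta}
\renewcommand{\phi}{\varphi}

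\begin{document}

\title{Generic quadratic polynomials are mateable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two quadratic polynomials are mated by gluing their Julia sets along opposite external angles. The mating is called topological if the resulting space is a sphere, and geometric if the dynamics on this sphere is that of a rational map.

We prove that the geometric mating exists for a generic pair of parameters in the boundaries of any two non-conjugate limbs of the Mandelbrot set, and for almost every pair of external angles in an open and dense set. We also prove that the topological mating exists for almost every pair from non-conjugate limbs.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A connected and locally connected polynomial Julia set is a quotient of the circle, and the angles that get identified with others are the \emph{biaccessible} ones. The mating construction of Douady and Hubbard imposes the identifications of two polynomials on a single circle. Bruin and Schleicher \cite{BS} name it as one of their reasons for estimating the size of the set of biaccessible angles. The basic question is whether the quotient is a sphere on which angle doubling becomes a rational map.

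For quadratic polynomials from complex conjugate limbs of the Mandelbrot set $\M$, the quotient is not a sphere. The \emph{quadratic mating conjecture} is the statement that there is no other obstruction; see \cite{Mi1}, \cite[Conjecture~2.4]{J1} and the survey \cite{Questions}. For postcritically finite polynomials this is the theorem of Rees, Shishikura and Tan Lei \cite{R2,Sh,T}, which Ha\"{\i}ssinsky and Tan Lei \cite{HT} extended to geometrically finite polynomials. Yampolsky and Zakeri \cite{YZ} mated Siegel polynomials of bounded type (see also \cite{BV}). Further matings have been constructed with the basilica \cite{AY,Du,Y} and from captures \cite{MT}. Jung \cite{J1} obtained topological matings for large families by bounding their ray connections explicitly. Recent work on ray connections of postcritically finite matings includes \cite{CL,So}.

In all these geometric matings, at least one of the polynomials has a non-repelling cycle or a finite critical orbit. A typical parameter in $\partial\M$, in the sense of category or of harmonic measure, has neither: its Julia set is a dendrite in which the critical orbit is dense. This paper is about pairs of such polynomials. For any two non-conjugate limbs, we show that
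\begin{itemize}
\item the geometric mating exists for a residual set of pairs of boundary parameters (Corollary~\ref{CorGeneric});
\item it exists for almost every pair of angles in an open and dense set, and hence for a set of positive measure in every open set (Theorem~\ref{ThmGeometric});
\item the topological mating exists for almost every pair of angles (Theorem~\ref{ThmTopological}).
\end{itemize}
We do not prove that the open set in the second statement has full measure.

Our rational maps are limits of postcritically finite matings. Such limits are delicate because mating is discontinuous, by examples of Epstein and others \cite{BV,Questions,J1}. The main step is to show that it is continuous at pairs of dyadic angles, in the strong sense that the sphere-filling curves of the matings converge uniformly (Section~\ref{sec:continuity}). This controls one fixed scale for all approximating maps at once, however long their critical orbits are. A condition on binary digits then carries the control to all small scales (Section~\ref{sec:geometric}). The theorem on topological matings is proved separately, using the scarcity of biaccessible angles (Section~\ref{sec:topological}).

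Several of the tools are classical. We use the contraction of Thurston's pullback map \cite{DH2}; its application to matings is studied in \cite{Sh,J2}. Pullbacks of bounded degree along first entries come from the theory of the Yoccoz puzzle \cite{H}. The idea of finding sets of positive measure near postcritically finite rational maps goes back to Rees \cite{R1}. The count in Lemma~\ref{LemLong} is a version of the upper bound $U_1(N)$ of \cite{BS}.

\section{Statements of Main Results}\label{sec:main}

\subsection{Rays and matings}

Let $p_c(z)=z^2+c$ and $\Circle=\R/\Z$, and let $f$ and $g$ be two such polynomials with connected and locally connected Julia sets. Add a circle at infinity to each dynamical plane, and glue the angle $t$ of $f$ to the angle $-t$ of $g$. This gives a sphere $\Sphere$ with a branched covering $F$ of degree $2$, the \emph{formal mating}. It acts on the equator $\Circle$ by $t\mapsto 2t$.

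The \emph{extended ray} at angle $t$ is the closed arc formed by the $t$-ray of $f$, the $(-t)$-ray of $g$, their landing points and the point $t$ of the equator. The \emph{ray classes} are the classes of the smallest equivalence relation that identifies all points of each extended ray. We say that $f$ and $g$ are \emph{topologically mateable} if the space of ray classes is a sphere. They are \emph{geometrically mateable} if, in addition, the map induced by $F$ is conjugate to a rational map by a homeomorphism that is conformal on the interiors of the filled-in Julia sets. In this paper these interiors are empty.

\subsection{Pairs of angles}

Write $c(t)$ for the landing point of the parameter ray at angle $t$, if it exists. To a pair $\theta=(\theta_1,\theta_2)$ we associate the polynomials
\[
f=p_{c(\theta_1)},\qquad g=p_{c(-\theta_2)} .
\]
With this sign, the critical values of $F$ lie on the extended rays at angles $\theta_1$ and $\theta_2$. By a \emph{wake} we mean the open interval of angles between the two parameter rays that land at the root of a limb of the main cardioid. Let
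\[
\A=\{\theta\in\Circle\times\Circle\colon \theta_1 \text{ and } \theta_2 \text{ lie in different wakes}\}.
\]
This open set describes the pairs from non-conjugate limbs. The union of the wakes is dense and has full measure in $\Circle$.

\begin{defin}{(Dyadic Pairs).}\label{DefDyadic}\lineclear
A pair $\theta\in\A$ is \emph{dyadic of generation $r$} if $\theta_1$ and $\theta_2$ are both odd multiples of $2^{-r}$. We always require $r\ge5$.
\end{defin}

\begin{defin}{(Simultaneous Jumps).}\label{DefJumps}\lineclear
A \emph{run} is a block of equal binary digits. A pair of irrational angles has \emph{simultaneous jumps} if for every $k$ there are infinitely many $J$ with the following property: each of the two binary expansions contains a run of length $J$, and in each of them the first such run continues for at least $k$ more digits. We denote the set of these pairs by $\G$.
\end{defin}

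The set $\G$ is a dense $G_\delta$ of full Lebesgue measure (Lemma~\ref{LemJumps}). For $\theta\in\G$, the polynomials $f$ and $g$ exist and have locally connected Julia sets (Lemma~\ref{LemLeaves}).

\subsection{Geometric matings}

\begin{thm}{(Existence of Geometric Matings).}\label{ThmGeometric}\lineclear
There is an open and dense set $\U\subset\A$, containing all dyadic pairs, such that for every $\theta\in\U\cap\G$ the polynomials $p_{c(\theta_1)}$ and $p_{c(-\theta_2)}$ are geometrically mateable. Their mating is realized by a limit of postcritically finite matings, with Julia set $\Cbar$.
\end{thm}

\begin{cor}{(Generic Polynomials are Mateable).}\label{CorGeneric}\lineclear
Let $\mathcal L$ and $\mathcal L'$ be limbs of $\M$ that are not complex conjugate. The geometrically mateable pairs are residual in $\partial\mathcal L\times\partial\mathcal L'$. Every non-empty open subset of $\partial\mathcal L\times\partial\mathcal L'$ contains a set of such pairs that has positive measure for the product of the harmonic measures.
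\end{cor}

The geometric mating of a dyadic pair $\theta$ is a rational map $R_\theta$ together with a continuous surjection $\gamma_\theta\colon\Circle\to\Cbar$ such that $\gamma_\theta(2t)=R_\theta(\gamma_\theta(t))$. We normalize by
\begin{equation}\label{EqNormal}
\gamma_\theta(\theta_1/2)=0,\qquad \gamma_\theta(\theta_2/2)=\infty,\qquad \gamma_\theta(0)=1 .
\end{equation}

\begin{thm}{(Continuity at Dyadic Pairs).}\label{ThmContinuity}\lineclear
Let $\theta^0$ be a dyadic pair. If $\theta\to\theta^0$ through dyadic pairs of arbitrary generations, then $\gamma_\theta\to\gamma_{\theta^0}$ uniformly and $R_\theta\to R_{\theta^0}$.
\end{thm}

\subsection{Topological matings}

For topological matings we do not need the set $\U$.

\begin{thm}{(Almost Every Topological Mating Exists).}\label{ThmTopological}\lineclear
For Lebesgue almost every $\theta\in\A$, the ray classes are trees, and there is a bound on the number of extended rays in any arc within a ray class. In particular, $p_{c(\theta_1)}$ and $p_{c(-\theta_2)}$ are topologically mateable.
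\end{thm}

\section{The Combinatorial Approach}\label{sec:combinatorial}

\subsection{Leaves and chains}

A \emph{$t$-leaf} is a pair of distinct angles whose dynamic rays land together for $p_{c(t)}$. Its \emph{length} is the distance between the two angles in $\Circle$. It is \emph{precritical} if some iterate of doubling maps it to $\{t/2,(t+1)/2\}$. The two closed arcs bounded by these last two angles are the \emph{$t$-halves} of the circle. We first collect some standard facts.

\begin{lem}{(Rays that Land Together).}\label{LemLeaves}\lineclear
Let $t\ne0$ be dyadic, or irrational with arbitrarily long runs.
\begin{enumerate}[\upshape(a)]
\item The impression of the parameter ray at angle $t$ is a single point $c(t)$. The Julia set of $p_{c(t)}$ is a locally connected dendrite, and the $t$-ray is the only ray landing at the critical value.
\item The rays at angles $x$ and $y$ land together if and only if, for every $n\ge0$, the angles $2^nx$ and $2^ny$ lie in a common $t$-half.
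\item Every closed equivalence relation on $\Circle$ that contains the precritical $t$-leaves contains all $t$-leaves.
\end{enumerate}
\end{lem}

\begin{proof}
For dyadic $t$, statements (a) and (b) are part of the theory of Misiurewicz parameters \cite{DH1}. Irrational angles that belong to the main cardioid or to a small copy of $\M$ have bounded runs. So in the second case, the parameters in the impression have only repelling cycles and are not infinitely renormalizable. By Yoccoz's theorems \cite{H}, their fibers in $\M$ and all fibers of their Julia sets are trivial. This gives (a), except for uniqueness of the ray, and the ``if'' part of (b); see \cite{K,Sch} and \cite[Section~3]{BS}.

If a second ray landed at the critical value, then $t$ would be an endpoint of the minor leaf, and no forward image of the minor leaf is shorter than the leaf itself \cite{Th}. The orbit of $t$ accumulates at $0$, so there would be a leaf with endpoint $0$, which is impossible. Hence only two rays land at the critical point. Every other point of the Julia set lies on one side of this ray pair, which gives the ``only if'' part of (b).

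By (b), precritical points are dense in every arc of the Julia set. Let $x$ and $y$ be adjacent among the finitely many angles of a point $z$, and take an arc from $z$ into the branch between these rays. The leaves of precritical points that tend to $z$ along this arc converge to $\{x,y\}$. This proves (c).
\end{proof}

Let dyadic angles $t_N$ tend to an irrational angle $t$ as in the lemma. We will use the following two consequences.
\begin{itemize}
\item[(L1)] Every limit of $t_N$-leaves is a $t$-leaf or a single angle, because the condition in (b) is closed.
\item[(L2)] Every precritical $t$-leaf is a limit of $t_N$-leaves. Indeed, the pairing of the preimages of $t$ up to a given order depends only on the position of $t$ among finitely many of these preimages, and $t$ equals none of them.
\end{itemize}

A \emph{chain} of length $n$ for the pair $\theta$ is a sequence of angles $x_0,\dots,x_n$ such that the pairs $\{x_{i-1},x_i\}$ are alternately $\theta_1$-leaves and $\theta_2$-leaves, starting with either kind. Two angles are in the same ray class if and only if a chain joins them. Angles may repeat in a chain, so a loop in a ray class yields chains of every length.

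\subsection{Pairs with simultaneous jumps}

\begin{lem}{(Simultaneous Jumps are Typical).}\label{LemJumps}\lineclear
The set $\G$ is a dense $G_\delta$ of full Lebesgue measure in $\Circle\times\Circle$.
\end{lem}

\begin{proof}
Let $\G_{k,M}$ be the set of irrational pairs for which some $J\ge M$ has the property in Definition~\ref{DefJumps}. Membership is witnessed by finitely many digits, so $\G_{k,M}$ is relatively open in the $G_\delta$ set of irrational pairs.

Prescribe the first $n$ digits of both angles and take $J>\max\{n,M\}$. Almost surely, each expansion completes a first run of length $J$, and it does so after the $n$-th digit. The following $k$ digits continue both runs with probability $4^{-k}$. Thus $\G_{k,M}$ occupies a proportion at least $4^{-k}$ of every dyadic square. By the Lebesgue density theorem it has full measure. Now $\G=\bigcap_{k,M}\G_{k,M}$.
\end{proof}

\section{Preliminaries on Postcritically Finite Matings}\label{sec:pcf}

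In this section $\theta$ is a dyadic pair of generation $r$. Let
\[
P=\{2^i\theta_j\colon i\ge0,\ j=1,2\}.
\]
The rays with angles in $P$ land at preimages of the $\beta$-fixed points. Since the two generations agree, none of them is precritical for either polynomial. Therefore each extended ray with angle in $P$ is a complete ray class. We call these the \emph{postcritical rays}. There are more than four of them.

For distinct points $u,v\in\Cbar\sm\{1\}$, let $R_{u,v}$ be the even quadratic rational map with $0\mapsto u$, $\infty\mapsto v$ and $1\mapsto1$. We need the following known results. Part (a) is due to Rees, Shishikura and Tan Lei \cite{R2,Sh,T}, with Moore's theorem \cite{PM} for the approximation by homeomorphisms. Part (b) is Thurston's theorem \cite{DH2} for a map with hyperbolic orbifold.

\begin{thm}{(Matings of Dyadic Pairs).}\label{ThmRST}\lineclear
\textup{(a)} There are a quadratic rational map $R$ and a continuous surjection $\pi\colon\Sphere\to\Cbar$ with $\pi\circ F=R\circ\pi$, whose fibers are the ray classes. The map $\pi$ is a uniform limit of orientation preserving homeomorphisms. The \emph{degenerate mating}, which is the Thurston map obtained from $F$ by collapsing the postcritical rays, is equivalent to $R$.

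\noindent
\textup{(b)} The pullback map of the degenerate mating has a unique fixed point in Teichm\"uller space. This point attracts every orbit, and the derivative there has spectral radius less than $1$.
\end{thm}

With the normalization \eqref{EqNormal}, the curve $\gamma=\gamma_\theta$ is the restriction of $\pi$ to the equator, and
\[
R=R_{\gamma(\theta_1),\gamma(\theta_2)},\qquad \gamma(t+\tfrac12)=-\gamma(t).
\]
Both critical orbits end at the repelling fixed point $1$, and neither critical point is postcritical.

The map $R$ uniformly expands its orbifold metric $d$, which induces the usual topology on $\Cbar$ \cite[\S19]{Mi2}. Lifting paths, we find $\lambda<1$ such that
\begin{equation}\label{EqExpand}
\min\{d(z,z'),\,d(z,-z')\}\le\lambda\, d(R(z),R(z'))\qquad\text{for all }z,z'.
\end{equation}
A \emph{pullback of order $n$} of a set is a component of its preimage under $R^{\circ n}$. Expansion also implies that the pullbacks of sufficiently small disks are uniformly small, have bounded degree, and shrink uniformly as $n\to\infty$.

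\subsection{The pullback iteration}

Let $\Hc$ be the set of continuous maps $\phi\colon\Sphere\to\Cbar$ of degree $1$ that send the angle $0$ to $1$, and whose non-trivial fibers are finitely many ray classes, among them all postcritical rays. For $\phi\in\Hc$ there is a unique $\phi'\in\Hc$ with
\begin{equation}\label{EqLift}
R_{\phi(\theta_1),\phi(\theta_2)}\circ\phi'=\phi\circ F .
\end{equation}
To see this, remove the extended rays at $\theta_1$ and $\theta_2$, and their images under $\phi$. Then $\phi$ is a homotopy equivalence between two annuli. It lifts to their double covers, and the lift extends over the two missing fibers. The map $\phi'$ takes opposite values at the two $F$-preimages of any point.

\begin{lem}{(Convergence of the Pullback Iteration).}\label{LemIteration}\lineclear
Let $\phi_0\in\Hc$ and $\phi_{k+1}=\phi_k'$. Then $\phi_k(t)\to\gamma(t)$ for every dyadic angle $t$.
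\end{lem}

\begin{proof}
Every $\phi\in\Hc$ descends to the sphere in which the postcritical rays are collapsed to marked points. There it is a limit of homeomorphisms and is injective on the marked points, so it defines a point $[\phi]$ of Teichm\"uller space. The same is true for $\pi$. By \eqref{EqLift}, the map $[\phi]\mapsto[\phi']$ is the pullback map of the degenerate mating, and $[\pi]$ is its fixed point. Hence $[\phi_k]\to[\pi]$. If $2^nt=0$ with $n\ge1$, then by lifting isotopies we see that $\phi_{k+n}(t)$ is a continuous function of $[\phi_k]$. Its value at $[\pi]$ is $\gamma(t)$.
\end{proof}

\subsection{Preimages of small continua}

We write $B(y,\rho)$ for a disk in the spherical metric.

\begin{lem}{(Bounded Degree Gives Few Intervals).}\label{LemTiles}\lineclear
Suppose that $\gamma$ maps every dyadic interval of length $2^{-l}$ to a set of diameter less than $\rho/8$. Let $Z$ be a continuum with $R^{\circ n}(Z)\subset B(y,\rho/8)$, and suppose that the pullback $W\supset Z$ of $B(y,\rho/4)$ of order $n$ has degree at most $D$.

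Then $\gamma^{-1}(Z)$ meets at most $2^lD$ closed dyadic intervals of length $2^{-n-l}$. Any two of them are joined by a sequence of such intervals in which consecutive ones intersect or contain the two ends of a $\theta_1$- or $\theta_2$-leaf.
\end{lem}

\begin{proof}
If $I$ is one of these intervals, then $\gamma(I)$ is connected, meets $Z$, and is mapped into $B(y,\rho/4)$ by $R^{\circ n}$. So $\gamma(I)\subset W$.

In the interior of each dyadic interval of length $2^{-l}$, choose an angle $t$ such that $\gamma(t)$ is not postcritical. Since $\gamma(x+\frac12)=-\gamma(x)$, the curve $\gamma$ maps the $2^n$ preimages of $t$ under $x\mapsto2^nx$ onto the $2^n$ preimages of $\gamma(t)$ under $R^{\circ n}$, hence bijectively. So at most $D$ of them are mapped into $W$. Each $I$ contains a preimage of one of the $2^l$ chosen angles, which proves the bound.

Let $S(I)$ be the union of the extended rays with angles in $I$; it is compact. The set $\pi^{-1}(Z)$ is connected because the fibers of $\pi$ are. It is covered by the sets $S(I)$ and meets each of them. Finally, $S(I)$ meets $S(I')$ only if $I$ and $I'$ intersect or are joined by a leaf.
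\end{proof}

\begin{cor}{(Chains of Dyadic Pairs).}\label{CorChains}\lineclear
For each dyadic pair, the lengths of chains are bounded.
\end{cor}

\begin{proof}
Apply Lemma~\ref{LemTiles} to single points $Z$, with $\rho$ small and $n\to\infty$. This bounds the number of angles in a ray class. No class contains a loop, since the quotient is a sphere. So the angles of a chain are distinct.
\end{proof}

\section{Continuity of mating at dyadic pairs}\label{sec:continuity}

To locate $\gamma_\theta$ for $\theta$ near $\theta^0$, we construct a set of maps close to $\gamma_{\theta^0}$ that is preserved by the pullback iteration of $\theta$. Two things have to be controlled. The first is the rational map in \eqref{EqLift}, which changes at every step; here we use Theorem~\ref{ThmRST}(b) for $\theta^0$ alone. The second is the way in which a lifted curve turns at a critical point. This is determined by the rays at the $\alpha$-fixed point of $f$, because they separate $\theta_1$ from $\theta_2$.

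\begin{proof}[Proof of Theorem~\ref{ThmContinuity}]
Write $R_0$, $\gamma_0$, $\pi_0$, $P$, $r$, $d$ and $\lambda$ for the objects of Section~\ref{sec:pcf} that belong to $\theta^0$.

\heading{The first $r$ postcritical points.}
Consider configurations $x=(x_{j,i})$, with $j=1,2$ and $0\le i<r$, close to the configuration $x^0$ given by $x^0_{j,i}=\gamma_0(2^i\theta^0_j)$. Put $R_x=R_{x_{1,0},x_{2,0}}$. For $y=(y_1,y_2)$ close to $(1,1)$, set $x_{j,r}=y_j$ and let $T(x,y)_{j,i}$ be the $R_x$-preimage of $x_{j,i+1}$ that is close to $x^0_{j,i}$. The map $T$ is holomorphic, and $T_0=T(\,\cdot\,,(1,1))$ fixes $x^0$.

After $r$ iterations of $T_0$, coordinates that belong to the same angle of $P$ agree. On such configurations, $T_0(x)$ depends only on the M\"obius class of $(x,1)$, and the induced map on these classes is Thurston's pullback map in a local chart. By Theorem~\ref{ThmRST}(b), the derivative of $T_0$ at $x^0$ has spectral radius less than $1$. So there are a norm and constants $\kappa<1$, $C_1$ and $\rho_0>0$ such that
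\begin{equation}\label{EqT}
\|T(x,y)-x^0\|\le\kappa\|x-x^0\|+C_1\max_j|y_j-1|
\end{equation}
whenever $x$ is close to $x^0$ and $|y_j-1|\le\rho_0$.

Increasing $\kappa$ and decreasing $\rho_0$, we may assume two more things for $x$ close to $x^0$. The map $R_x$ is injective on the closed $\rho_0$-disk about each point of $\gamma_0(P)$. Its inverse branch $\iota_x$ fixing $1$ satisfies
\begin{equation}\label{EqIota}
|\iota_x(z)-1|\le\kappa|z-1|\qquad\text{for }|z-1|\le\rho_0 .
\end{equation}

\heading{Choice of constants.}
Let $s(t)=d(\gamma_0(t/2),-\gamma_0(t/2))$ be the distance between the two preimages of $\gamma_0(t)$. This function vanishes only at $\theta^0_1$ and $\theta^0_2$. Since $\gamma_0^{-1}(1)=\{0\}$, linearization at $1$ gives $|\gamma_0(t)-1|\asymp|t|^{2b}$ near $t=0$, where $4^b=|R_0'(1)|$. The map $R_0^{\circ(r+1)}$ sends each critical point to $1$ with local degree $2$, and $d$ is comparable to the spherical metric near the critical points. Hence $s(t)\asymp|t-\theta_j^0|^b$ near $\theta^0_j$. In particular, there is $C_2$ such that
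\begin{equation}\label{EqSep}
s(\tilde t)\le C_2\,s(t)\quad\text{if $t$ is near $\theta^0_j$ and $\tilde t$ is between $\theta_j^0$ and $t$.}
\end{equation}

Choose $a>0$ with $\lambda<2^{-a}$. For a small $\delta>0$, define the weight
\[
w(t)=\max\{\delta,\dist(t,P)\}^a .
\]
Since $P$ is forward invariant, $w(2t)\le2^aw(t)$. Let $I_j$ be the closed $\delta$-neighborhood of $\theta^0_j$, on which $w=\delta^a$. We fix $\delta$ so small that \eqref{EqSep} holds on $I_j$, that $I_j$ lies in the wake of $\theta_j^0$ and contains no angle of the $\alpha$-fixed point of $p_{c(\theta_1^0)}$, and that
\begin{equation}\label{EqDelta}
(1+3C_2)\,\delta^a\le w(t)\qquad\text{whenever }2t\in I_1\cup I_2 .
\end{equation}
This is possible because the preimages of $\theta_1^0$ and $\theta_2^0$ are not in $P$.

Let $\eps>0$ be any number so small that $s>3\eps$ outside $I_1\cup I_2$, and that the $d$-ball of radius $2\eps$ about each point of $\gamma_0(P)$ lies in the $\rho_0$-disk about that point. Let $I_j^*\subset I_j$ be the smallest closed interval containing all $t\in I_j$ with $s(t)\le3\eps\delta^a$, and let $I^*=I_1^*\cup I_2^*$. Then
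\begin{equation}\label{EqZones}
s>3\eps w\ \text{ outside } I^*,\qquad s\le3C_2\,\eps\delta^a\ \text{ on } I^* .
\end{equation}
Choose $\eta>0$ so small that $\|x-x^0\|\le\eta$ implies \eqref{EqT}, \eqref{EqIota} and
\begin{equation}\label{EqEta}
\lambda\,\sup_z d(R_x(z),R_0(z))\le(2^{-a}-\lambda)\,\eps\delta^a .
\end{equation}
Finally, choose $m$ with $C_1\rho_0\kappa^m\le(1-\kappa)\eta$.

\heading{The invariant set.}
Let $\theta$ be a dyadic pair that is close to $\theta^0$, depending on these constants, and let $F$ be its formal mating. Let $E\subset\Sphere$ be the union of the equator, the $\alpha$-fixed point of $f$, and the rays of $f$ that land there. Then $F(E)=E$, and $F^{-1}(E)$ is obtained from $E$ by adding the point $-\alpha$ and its rays. The angles of $\pm\alpha$ are the same as for $\theta^0$. So $\gamma_0$ extends continuously to $F^{-1}(E)$, constant along each ray.

For $z\in F^{-1}(E)$, let $t(z)$ be its angle. At $\pm\alpha$, the statements below are meant for each of the angles of that point. Consider the following conditions on $\phi\in\Hc$, where $x(\phi)_{j,i}=\phi(2^i\theta_j)$:
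\begin{enumerate}[\upshape(i)]
\item $d(\phi(z),\gamma_0(z))\le\eps\, w(t(z))$ for all $z\in E$;
\item $|\phi(2^{r+i}\theta_j)-1|\le\rho_0\kappa^{m-i}$ for $0\le i\le m$ and $j=1,2$;
\item $\|x(\phi)-x^0\|\le\eta$.
\end{enumerate}

These conditions can be satisfied. The postcritical rays of $\theta$ are finitely many disjoint arcs, each meeting $E$ in a single point of the equator. So there is a homeomorphism from the sphere of $\theta$ to the sphere of $\theta^0$ that is the identity on the equator, matches the rays at $\alpha$, and makes all these arcs as small as we like. Follow it by a homeomorphism close to $\pi_0$, and then by a map close to the identity that collapses the small arcs and sends the image of the angle $0$ to $1$. This gives maps $\phi\in\Hc$ arbitrarily close to $\gamma_0$ on $E$. They satisfy (i). They satisfy (ii) and (iii) if $\theta$ is close to $\theta^0$, since only the first $r+m$ iterates are involved.

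We claim that if $\phi$ satisfies (i)--(iii), then so does $\phi'$.

\heading{Condition (i).}
Let $x=x(\phi)$, let $z\in F^{-1}(E)$, and put $t=t(z)$. We have
\[
R_x(\phi'(z))=\phi(F(z)),\qquad R_0(\gamma_0(z))=\gamma_0(F(z)).
\]
Therefore \eqref{EqExpand}, (i) and \eqref{EqEta} give
\begin{equation}\label{EqSign}
d(\phi'(z),\pm\gamma_0(z))\le2^{-a}\eps\,w(2t)\le\eps\,w(t)
\end{equation}
for at least one choice of sign.

If $2t\in I^*$, the sign does not matter. Indeed, \eqref{EqSign}, \eqref{EqZones} and \eqref{EqDelta} give
\[
d(\phi'(z),\gamma_0(z))\le\eps\delta^a+s(2t)\le(1+3C_2)\,\eps\delta^a\le\eps\,w(t).
\]

If $2t\notin I^*$, then by \eqref{EqZones} the first inequality in \eqref{EqSign} holds for exactly one sign. This sign is the same for both preimages of $F(z)$, because $\phi'$ and $\gamma_0$ both take opposite values at them. So it is a function on $E\sm I^*$, and by continuity it is locally constant.

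Now $E\sm I^*$ is connected. The two angles that bound the wake of $\theta_1$ separate $I_1^*$ from $I_2^*$, so they lie in different components of $\Circle\sm I^*$, and their rays meet at $\alpha$. At the angle $0$ we have $\phi'=\gamma_0=1$. Thus the sign is $+$ everywhere, and (i) holds for $\phi'$.

\heading{Conditions (ii) and (iii).}
By (i) for $\phi'$, and since $\theta$ is close to $\theta^0$, the point $\phi'(2^i\theta_j)$ lies in the $\rho_0$-disk about $\gamma_0(2^i\theta^0_j)$ for $0\le i\le r+m$. This gives (ii) for $i=m$. It also identifies the inverse branches in \eqref{EqLift}: for $0\le i<m$,
\[
\phi'(2^{r+i}\theta_j)=\iota_x\bigl(\phi(2^{r+i+1}\theta_j)\bigr),
\]
and $x(\phi')=T(x,y)$ with $y_j=\phi(2^r\theta_j)$. So (ii) follows from \eqref{EqIota}, and \eqref{EqT} gives
\[
\|x(\phi')-x^0\|\le\kappa\eta+C_1\rho_0\kappa^m\le\eta .
\]

\medskip
This proves the claim. All maps $\phi_k$ of the pullback iteration therefore satisfy (i). By Lemma~\ref{LemIteration}, $d(\gamma_\theta(t),\gamma_0(t))\le\eps$ for dyadic $t$, and hence for all $t$. Since $\eps$ was arbitrarily small, $\gamma_\theta\to\gamma_0$ uniformly. Finally, $R_\theta=R_{\gamma_\theta(\theta_1),\gamma_\theta(\theta_2)}\to R_0$.
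\end{proof}

\section{Geometric matings as limits}\label{sec:geometric}

\subsection{The open set $\U$}

Fix a dyadic pair $\theta^0$ with mating $R_0$, $\gamma_0$. In this section distances in $\Cbar$ are spherical, and $\|t\|$ is the distance from $t$ to $0$ in $\Circle$. We choose a small $\rho>0$, an integer $L$, and a compact neighborhood $\mathcal N$ of $R_0$ among the maps $R_{u,v}$, such that every $R\in\mathcal N$ has the following properties.
\begin{itemize}
\item[(P1)] $R$ is injective on $B(1,2\rho)$, and its inverse branch $\iota$ fixing $1$ is a strict contraction of this disk.
\item[(P2)] No pullback of a disk of radius at most $\rho$ contains both critical values. In particular, all these pullbacks are simply connected.
\item[(P3)] Every such pullback of order at least $L$ has diameter less than $\rho/10$.
\end{itemize}
Property (P1) holds because $1$ is repelling. For $R_0$, we can arrange that all pullbacks of disks of radius $2\rho$ are much smaller than the distance between the critical values, and that those of order at least $L$ have diameter less than $\rho/10$. For $R$ near $R_0$, a pullback of order less than $2L$ of a disk of radius $\rho$ lies in a pullback under $R_0$ of the doubled disk. Higher orders are sums of integers in $[L,2L)$, so (P2) and (P3) follow.

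Next choose a small $\delta_0>0$ such that $\gamma_0(t)\in B(1,\rho/4)$ for $\|t\|\le\delta_0$. Choose $\eps<\rho/24$ such that $\dist(\gamma_0(t),1)>2\eps$ for $\|t\|\ge\delta_0/2$. Choose $l$ such that $\gamma_0$ maps intervals of length $2^{-l}$ to sets of diameter less than $\eps$. By Theorem~\ref{ThmContinuity}, there is an open neighborhood $V(\theta^0)\subset\A$ of $\theta^0$ in which every dyadic pair $\theta$ satisfies
\begin{equation}\label{EqClose}
R_\theta\in\mathcal N,\qquad \sup_t\,\dist(\gamma_\theta(t),\gamma_0(t))\le\eps .
\end{equation}
We define $\U$ as the union of all the sets $V(\theta^0)$. It is open and dense in $\A$.

\subsection{The limit map}

Fix $\theta\in V(\theta^0)\cap\G$. Take dyadic pairs $\theta^N\to\theta$ in $V(\theta^0)$, with matings $R_N$, $\gamma_N$. After passing to a subsequence, $R_N\to R\in\mathcal N$. Let $u_1=R(0)$ and $u_2=R(\infty)$ be the critical values. Passing to the limit in \eqref{EqClose} gives
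\begin{equation}\label{EqShadow}
\dist\bigl(R^{\circ i}(u_j),\gamma_0(2^i\theta_j)\bigr)\le\eps\qquad\text{for all }i\ge0 .
\end{equation}
Let $B_q\supset B'_q\supset B''_q$ be the images under $\iota^{\circ q}$ of the disks about $1$ with radii $\rho$, $\rho/2$ and $\rho/4$.

\begin{lem}{(Both Critical Orbits Jump).}\label{LemScales}\lineclear
There are infinitely many $q$ such that the orbits of $u_1$ and $u_2$ both visit $B_q$, and the first visit of each lies in $B''_q$.
\end{lem}

\begin{proof}
Put $\mu=|R'(1)|>1$. Let $z=R^{\circ i}(u_j)$ and $t=2^i\theta_j$. If $\|t\|>\delta_0$, then $\dist(z,1)\ge\eps$ by \eqref{EqShadow}. Otherwise let $n$ be maximal with $2^n\|t\|\le\delta_0$. By \eqref{EqShadow}, the points $z,\dots,R^{\circ n}(z)$ lie in $B(1,\rho/2)$, and the last one has distance at least $\eps$ from $1$. By (P1), $z=\iota^{\circ n}(R^{\circ n}(z))$. Linearizing, we obtain in both cases
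\[
\dist(R^{\circ i}(u_j),1)\asymp\mu^{\log_2\|2^i\theta_j\|},
\]
with constants independent of $i$.

Take $k$ and $J$ as in Definition~\ref{DefJumps}. For each $j$ there is a time $n_j$ such that $\|2^{n_j}\theta_j\|<2^{-J-k}$, while $\|2^i\theta_j\|>2^{-J}$ for $i<n_j$. The sets $B_q$ and $B''_q$ are comparable to round disks of radius $\mu^{-q}$. So there is a constant $q_0$ such that, for $q=J+q_0$, the orbit of $u_j$ avoids $B_q$ before time $n_j$. If $k$ is large enough, independently of $J$, then the orbit is in $B''_q$ at time $n_j$.
\end{proof}

For $z\in\Cbar$, let $W_n(z)$ be the pullback of order $n$ of $B(R^{\circ n}(z),\rho/2)$ that contains $z$.

\begin{lem}{(Pullbacks Shrink to Points).}\label{LemShrink}\lineclear
For every $z\in\Cbar$ there is $D$ such that $R^{\circ n}$ has degree at most $D$ on $W_n(z)$ for infinitely many $n$. Moreover, $\bigcap_nW_n(z)=\{z\}$.
\end{lem}

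\begin{proof}
Let $q$ be as in Lemma~\ref{LemScales}, and let $n_j$ be the time of the first visit of $u_j$ to $B_q$. We use the following observation. If a connected set $W$ meets $B_q''$, and $R^{\circ q}(W)$ has diameter less than $\rho/10$, then $W\subset B'_q$. This holds because $B'_q$ is a component of the preimage of $B(1,\rho/2)$ under $R^{\circ q}$.

\heading{Case 1:} the orbit of $z$ visits $B'_q$ for every such $q$. Let $n$ be the time of the first visit. Let $X_0,\dots,X_n=B_q$ be the pullbacks of $B_q$ along the orbit, so that $R^{\circ i}(z)\in X_i$.

Suppose that $u_j\in X_i$. Then $n-i\ge n_j$, and $X_{i+n_j}$ meets $B''_q$. The set $R^{\circ q}(X_{i+n_j})$ lies in a pullback of $B(1,\rho)$ of order $n-i-n_j$. If this order were at least $L$, then (P3) and the observation would give $X_{i+n_j}\subset B'_q$, contrary to the choice of $n$. So each critical value lies in at most $L$ of the sets $X_i$. By (P2), the map $R^{\circ(n+q)}\colon X_0\to B(1,\rho)$ has degree at most $4^L$. Since $W_{n+q}(z)\subset X_0$ and $q$ is arbitrarily large, we can take $D=4^L$.

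\heading{Case 2:} the orbit of $z$ avoids $B'_q$ for one such $q$. Let $n$ be arbitrary, and put $X_i=R^{\circ i}(W_n(z))$. If $u_j\in X_i$ with $n-i\ge n_j+q+L$, then in the same way $X_{i+n_j}\subset B'_q$, which is impossible. So the degree on $W_n(z)$ is bounded independently of $n$.

\medskip
For the last statement, let $W'_n\ni z$ be the pullback of order $n$ of $B(R^{\circ n}(z),\rho/4)$. When the degree on $W_n(z)$ is at most $D$, the modulus of the annulus $W_n(z)\sm\overline{W'_n}$ is bounded below in terms of $D$. By (P3), $W_{n'}(z)\subset W'_n$ for $n'\ge n+L$. So infinitely many of these annuli are disjoint and nested, and Gr\"otzsch's inequality finishes the proof.
\end{proof}

\subsection{The limit map is the mating}

\begin{proof}[Proof of Theorem~\ref{ThmGeometric}]
We keep the notation above.

\heading{The curves $\gamma_N$ are equicontinuous.}
Otherwise, along a subsequence, there are intervals $I_N$ with lengths tending to $0$ such that $\gamma_N(I_N)$ converges to a non-degenerate continuum $Z$. For each $n$, the set $R^{\circ n}(Z)$ is the limit of $\gamma_N(2^nI_N)$. By \eqref{EqClose} its diameter is at most $2\eps<\rho/2$. So for $z\in Z$ we have $Z\subset W_n(z)$ for all $n$. This contradicts Lemma~\ref{LemShrink}.

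After passing to a subsequence, the curves $\gamma_N$ converge uniformly to a continuous surjection $\gamma\colon\Circle\to\Cbar$ with $\gamma(2t)=R(\gamma(t))$.

\heading{The curve $\gamma$ is constant on ray classes.}
The curve $\gamma_N$ identifies the ends of every $\theta^N_j$-leaf. By (L2), $\gamma$ identifies the ends of every precritical $\theta_j$-leaf. By Lemma~\ref{LemLeaves}(c), it identifies the ends of every $\theta_j$-leaf.

\heading{The curve $\gamma$ makes no other identifications.}
Suppose that $\gamma(x)=\gamma(x')=z$. Take $D$ and one of the infinitely many $n$ from Lemma~\ref{LemShrink}, and put $y=R^{\circ n}(z)$. Let $Z$ be a closed disk about $z$ with $R^{\circ n}(Z)\subset B(y,\rho/8)$.

For large $N$, the disk $Z$ contains $\gamma_N(x)$ and $\gamma_N(x')$, and $R_N^{\circ n}(Z)\subset B(y,\rho/8)$. Also $R_N^{\circ n}$ is so close to $R^{\circ n}$ that the image of $\partial W_n(z)$ avoids $B(y,\rho/3)$. By the argument principle, the pullback of $B(y,\rho/4)$ under $R_N^{\circ n}$ that contains $Z$ has degree at most $D$. By \eqref{EqClose}, $\gamma_N$ maps intervals of length $2^{-l}$ to sets of diameter less than $3\eps<\rho/8$.

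So Lemma~\ref{LemTiles} applies to $\theta^N$. It joins $x$ to $x'$ by a sequence of at most $2^lD$ intervals of length $2^{-n-l}$, in which consecutive intervals intersect or are joined by a $\theta_1^N$- or $\theta_2^N$-leaf.

The bound $2^lD$ depends on neither $n$ nor $N$. Let $n\to\infty$, with $N=N(n)\to\infty$ large enough, and pass to a subsequence along which the number of intervals is constant and each interval converges to an angle. By (L1), consecutive limit angles are equal or form a $\theta_1$- or $\theta_2$-leaf. Thus $x$ and $x'$ lie in the same ray class.

\heading{Conclusion.}
Both Julia sets are locally connected dendrites, so every point of $\Sphere$ lies on an extended ray, and these rays depend continuously on the angle. Hence $\gamma$ extends to a continuous surjection $\Sphere\to\Cbar$ whose fibers are exactly the ray classes. It induces a homeomorphism from the space of ray classes to $\Cbar$, which conjugates the map induced by $F$ to $R$. Every open set in $\Cbar$ contains the image of an interval under $\gamma$, so some iterate of $R$ maps it onto $\Cbar$. Therefore the Julia set of $R$ is $\Cbar$.
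\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorGeneric}]
Every point of $\partial\M$ lies in the impression of some parameter ray, and impressions depend upper semicontinuously on the angle. The parameters $c(t)$ with $t$ dyadic are dense in the boundary of each limb, and they have trivial fibers \cite{Sch}. So for such $t$, impressions at angles near $t$ are near $c(t)$, and parameters near $c(t)$ lie only in impressions at angles near $t$.

Consequently, every non-empty open subset of $\partial\mathcal L\times\partial\mathcal L'$ contains the impressions that belong to some open set of pairs $\theta$. This open set meets $\U\cap\G$ in positive Lebesgue measure. Harmonic measure is the image of Lebesgue measure under the landing map, which proves the second statement.

For the first, write $\U\cap\G=\bigcap_nO_n$ with $O_n$ open and dense in $\A$. The parameter pairs of the dyadic pairs in $O_n$ are dense in $\partial\mathcal L\times\partial\mathcal L'$. Each has a neighborhood that meets only impressions of pairs in $O_n$. The union $O'_n$ of these neighborhoods is open and dense. A point of $\bigcap_nO'_n$ lies in the impression of a pair $\theta\in\U\cap\G$, and by Lemma~\ref{LemLeaves}(a) it equals $(c(\theta_1),c(-\theta_2))$.
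\end{proof}

\section{Biaccessibility and Topological Matings}\label{sec:topological}

We call a leaf \emph{long} if its length exceeds $1/4$, and \emph{short} otherwise. The length of a short leaf doubles under angle doubling. A long $t$-leaf lies in a $t$-half, so its image, unless it degenerates, has $t$ on the shorter closed arc between its ends. Thus a leaf can become very short only by following the orbit of $t$. We will show that, almost surely, this eventually stops happening to any leaf that is attached to a leaf of the other polynomial.

\begin{lem}{(Few Angles Belong to Long Leaves).}\label{LemLong}\lineclear
Let $t$ be irrational with arbitrarily long runs, and let $X(t)$ be the set of endpoints of long $t$-leaves. There are $C>0$ and $\sigma<1$ such that the $2^{-n}$-neighborhood of $X(t)$ has measure at most $C\sigma^n$ for all $n$.
\end{lem}

\begin{proof}
Two long leaves in the same $t$-half with different landing points are nested. So the landing points of all long leaves lie on one arc $A$ of the Julia set. Write $p=p_{c(t)}$ and $c_i=p^{\circ i}(0)$. Cut $A$ at the points that reach $0$ in fewer than $n$ steps, and call the pieces \emph{$n$-laps}. Thus an $n$-lap splits into two $(n+1)$-laps exactly when its image under $p^{\circ n}$ contains $0$ in its interior.

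Since $t\ne1/2$, there is $k\ge2$ such that $c_k$ and $c_1$ are on the same side of $0$. Suppose that a lap and all its descendants split in each of $k$ successive steps. After the first step, some descendant has an image with endpoint $c_1$. After the second, some descendant has image $[c_1,c_2]$. After the $k$-th, some descendant has image $[c_1,c_k]$, and this one does not split. So every lap has at most $2^{k+1}-1$ descendants after $k+1$ steps, and the number of $n$-laps is $O((2^{k+1}-1)^{n/(k+1)})$.

The angles of interior points of an $n$-lap have the same itinerary with respect to the $t$-halves for $n$ steps. By \cite[Lemma~4.1]{BS}, the angles with a given such itinerary form at most $n$ arcs of total length $2^{-n}$. The endpoints of a lap contribute a bounded number of further angles. Hence the measure in question is $O\bigl(n\,(1-2^{-k-1})^{n/(k+1)}\bigr)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmTopological}]
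By Lemma~\ref{LemLong}, the Borel--Cantelli lemma and Fubini's theorem, almost every $\theta\in\A\cap\G$ has the following property. There is $m_0\ge1$ such that for all $m\ge m_0$, all $0\le i\le2m$ and $\{j,j'\}=\{1,2\}$,
\begin{equation}\label{EqTypical}
\dist(2^i\theta_j,X(\theta_{j'}))>2^{-m}
\quad\text{and}\quad
\dist(2^i\theta_j,\theta_{j'})>2^{-m}.
\end{equation}
Fix such a pair, and put $\delta=4^{-m_0}$.

\heading{Claim:} \emph{if a $\theta_1$-leaf and a $\theta_2$-leaf have a common endpoint $x$, then all sufficiently late images of both have length at least $\delta$.}

\medskip
Every leaf has a long forward image, possibly itself. So by \eqref{EqTypical}, $\theta_j$ is not an endpoint of a $\theta_{j'}$-leaf. It follows that neither of our two leaves ever degenerates. Indeed, when the first one does, say the $\theta_j$-leaf, the common endpoint is at $\theta_j$. The other leaf is then non-degenerate, because $\theta_1\ne\theta_2$, and has $\theta_j$ as an endpoint.

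Say that one of the leaves \emph{drops} at time $n$ if it is long at time $n-1$ and has length $\ell\le\delta$ at time $n$. It suffices to show that there are only finitely many drops. Let $n_0$ be a time by which both leaves have been long, and let $\ell_0>0$ be the least length that either has up to time $n_0$.

Suppose that the $\theta_j$-leaf drops to length $\ell$ at a time $n>n_0$. Define $m\ge m_0$ by $4^{-m-1}<\ell\le4^{-m}$. Then $2^nx$ is within $\ell$ of $\theta_j$, so $2^{n+i}x$ is within $2^{-m}$ of $2^i\theta_j$ for $0\le i\le m$. By the first inequality in \eqref{EqTypical}, the $\theta_{j'}$-leaf is short at all times $n,\dots,n+m$. Hence its length at time $n$ is at most $2^{-m-2}$.

Let $n-i-1$ be the last earlier time at which the $\theta_{j'}$-leaf was long. Its shorter arc contains $\theta_{j'}$ at time $n-i$, and $2^i\theta_{j'}$ at time $n$. So
\[
\dist(2^i\theta_{j'},\theta_j)\le2^{-m-2}+\ell\le2^{-m},
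\]
and the second inequality in \eqref{EqTypical} gives $i>2m$. Therefore the $\theta_{j'}$-leaf drops at time $n-i$, to a length
\[
\ell'\le2^{-i-m-2}<\ell/2 .
\]

Repeating this argument, we find earlier and earlier drops to smaller and smaller lengths, until we reach a time at most $n_0$. All these lengths are then at least $\ell_0$. So there are at most $\log_2(1/\ell_0)$ steps, and each goes back in time by at most $\log_2(1/\ell_0)$. This bounds $n$ and proves the claim.

\medskip
By Lemma~\ref{LemLeaves}(a) and compactness, the endpoints of $\theta_j$-leaves of length at least $\delta$ avoid a neighborhood of $\theta_j$. Choose a dyadic pair $\theta'$ such that each $\theta'_j$ is in an interval about $\theta_j$ within this neighborhood. Consider a $\theta_j$-leaf all of whose forward images have length at least $\delta$. Each of these images lies in a $\theta_j$-half, and none has an endpoint that is passed when the boundary of the halves moves from $\theta_j$ to $\theta_j'$. So each lies in a $\theta'_j$-half as well. By Lemma~\ref{LemLeaves}(b), the leaf is a $\theta'_j$-leaf.

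By the claim, every chain for $\theta$ of length at least $2$ therefore has a forward image that is a chain for $\theta'$ of the same length. Corollary~\ref{CorChains} bounds this length. Hence the ray classes of $\theta$ contain no loops, and their arcs contain boundedly many extended rays. Under these two conditions the ray equivalence relation is closed and Moore's theorem applies, so the quotient is a sphere; this is Epstein's criterion, see \cite{PM} and \cite[Proposition~2.5]{J1}.
\end{proof}

\begin{thebibliography}{BEK+}

\bibitem[AY]{AY} Magnus Aspenberg, Michael Yampolsky,
\emph{Mating non-renormalizable quadratic polynomials},
Commun. Math. Phys. \textbf{287} (2009), 1--40.

\bibitem[BV]{BV} Gamaliel Bl\'e, Rogelio Valdez,
\emph{Mating a Siegel disk with the Julia set of a real quadratic polynomial},
Conform. Geom. Dyn. \textbf{10} (2006), 257--284.

\bibitem[BS]{BS} Henk Bruin, Dierk Schleicher,
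\emph{Hausdorff dimension of biaccessible angles for quadratic polynomials},
arXiv:1205.2544.

\bibitem[BEK+]{Questions} Xavier Buff, Adam Epstein, Sarah Koch, Daniel Meyer, Kevin Pilgrim, Mary Rees, Tan Lei,
\emph{Questions about polynomial matings},
Ann. Fac. Sci. Toulouse Math. \textbf{21} (2012), 1149--1176.

\bibitem[CL]{CL} Danny Calegari, Ino Loukidou,
\emph{CaTherine wheels},
Preprint 2026, arXiv:2604.24619.

\bibitem[DH1]{DH1} Adrien Douady, John Hubbard,
\emph{\'Etude dynamique des polyn\^omes complexes I, II},
Publ. Math. Orsay (1984--85).

\bibitem[DH2]{DH2} Adrien Douady, John Hubbard,
\emph{A proof of Thurston's topological characterization of rational functions},
Acta Math. \textbf{171} (1993), 263--297.

\bibitem[Du]{Du} Dzmitry Dudko,
\emph{Matings with laminations},
Preprint 2011, arXiv:1112.4780.

\bibitem[HT]{HT} Peter Ha\"{\i}ssinsky, Tan Lei,
\emph{Convergence of pinching deformations and matings of geometrically finite polynomials},
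Fund. Math. \textbf{181} (2004), 143--188.

\bibitem[H]{H} John Hubbard,
\emph{Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz},
in: Topological Methods in Modern Mathematics, Publish or Perish (1993), 467--511.

\bibitem[J1]{J1} Wolf Jung,
\emph{Quadratic matings and ray connections},
Preprint 2017, arXiv:1707.00630.

\bibitem[J2]{J2} Wolf Jung,
\emph{The Thurston Algorithm for quadratic matings},
Preprint 2017, arXiv:1706.04177.

\bibitem[K]{K} Jan Kiwi,
\emph{Real laminations and the topological dynamics of complex polynomials},
Adv. Math. \textbf{184} (2004), 207--267.

\bibitem[MT]{MT} Inna Mashanova, Vladlen Timorin,
\emph{Captures, matings and regluings},
Ann. Fac. Sci. Toulouse Math. \textbf{21} (2012), 877--906.

\bibitem[Mi1]{Mi1} John Milnor,
\emph{Geometry and dynamics of quadratic rational maps},
Experiment. Math. \textbf{2} (1993), 37--83.

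\bibitem[Mi2]{Mi2} John Milnor,
\emph{Dynamics in one complex variable}, third edition,
Princeton University Press (2006).

\bibitem[PM]{PM} Carsten Lunde Petersen, Daniel Meyer,
\emph{On the notions of mating},
Ann. Fac. Sci. Toulouse Math. \textbf{21} (2012), 839--876.

\bibitem[R1]{R1} Mary Rees,
\emph{Positive measure sets of ergodic rational maps},
Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 383--407.

\bibitem[R2]{R2} Mary Rees,
\emph{A partial description of parameter space of rational maps of degree two: Part I},
Acta Math. \textbf{168} (1992), 11--87.

\bibitem[Sch]{Sch} Dierk Schleicher,
\emph{On fibers and local connectivity of Mandelbrot and Multibrot sets},
Proc. Sympos. Pure Math. \textbf{72}, Amer. Math. Soc. (2004), 477--507.

\bibitem[Sh]{Sh} Mitsuhiro Shishikura,
\emph{On a theorem of M. Rees for matings of polynomials},
in: The Mandelbrot set, theme and variations, Cambridge University Press (2000), 289--305.

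\bibitem[So]{So} Eduardo Ventilari Sodr\'e,
\emph{Quadratic Hubbard trees, automata, and ray connections},
Preprint 2026, arXiv:2611.04190.

\bibitem[T]{T} Tan Lei,
\emph{Matings of quadratic polynomials},
Ergod. Th. \& Dynam. Sys. \textbf{12} (1992), 589--620.

\bibitem[Th]{Th} William Thurston,
\emph{On the geometry and dynamics of iterated rational maps},
in: Complex dynamics, families and friends, A K Peters (2009), 3--109.

\bibitem[YZ]{YZ} Michael Yampolsky, Saeed Zakeri,
\emph{Mating Siegel quadratic polynomials},
J. Amer. Math. Soc. \textbf{14} (2001), 25--78.

\bibitem[Y]{Y} Jonguk Yang,
\emph{Mating the Basilica with a Siegel disk},
arXiv:1410.3175.

\end{thebibliography}
\end{document}
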